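\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\A}{\mathbb A}
\newcommand{\Or}{\mathrm O}
\newcommand{\R}{\mathrm R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\hf}{\tfrac12}

\begin{document}

\title{The Ichino--Ikeda Conjecture for Orthogonal Groups via Automorphic Descent}
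\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By performing two automorphic descents in succession, we prove the Ichino--Ikeda conjecture (the refined global Gross--Prasad conjecture) for $\Or(n+1)\times\Or(n)$. The formula holds, with its exact constant, for all tempered cuspidal representations, in every rank and over every number field.
\end{abstract}

\maketitle

\section{Introduction}

Let $W\subset V$ be orthogonal spaces over a number field with $\dim V=\dim W+1$. In \cite{GP}, Gross--Prasad conjectured that the period of a tempered cusp form on $\SO(V)\times\SO(W)$ along $\SO(W)$ is governed by a central Rankin--Selberg $L$-value. Ichino--Ikeda \cite{II} refined this to an exact formula for the square of the period. Later Xue \cite[\S6]{Xue} stated it for full orthogonal groups, where no correction for automorphic multiplicities is needed. The conjecture involves all pure inner forms, so it rests on the local Langlands correspondence of Chen--Zou \cite{CZ1} and on the classifications in \cite{Art,CZ2,Ish}.

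The formula is known for $\dim W=2$ \cite{Wa1}, for $\dim W=3$ \cite{Ich}, and for certain endoscopic representations when $\dim W=4$ \cite{GI}. Its unitary analogue has been proved by the Jacquet--Rallis trace formula \cite{Zha,BLZZ,BCZ}. For orthogonal groups of general rank, Jiang--Zhang \cite{JZ} showed that a non-zero period forces a non-zero $L$-value, and obtained the converse under a global hypothesis. Recently Mao--Wan \cite{MaW} proposed a relative trace formula for the problem and proved its fundamental lemma.

In this paper we prove the conjecture in every rank, with no condition on ramification or on the archimedean places (Theorem \ref{main}). Let $\tau$ and $\xi$ be the parameters for $V$ and $W$, and suppose that $L(\hf,\tau\times\xi)\ne0$. From the cusp forms on $\SO(W)$ we build a residual representation, and we descend it twice:
\[
\xi\boxtimes S_3\boxplus\tau\boxtimes S_2\ \rightsquigarrow\ \xi\boxtimes S_2\boxplus\tau\ \rightsquigarrow\ \xi .
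\]
Each descent produces one factor of the Gross--Prasad period. Their composite, however, is an integral transform of a Whittaker coefficient of a general linear group, and hence is Eulerian. The resulting local factors are identified with integrals of matrix coefficients by the Plancherel formula. We use the endoscopic classification (see \cite{AGIKMS,HD} for its foundations), the local Gross--Prasad conjecture and the formal degree conjecture as known results. Bessel periods of higher corank are not treated.

Several ideas are borrowed from earlier work. Automorphic descent and exchange of roots are due to Ginzburg--Rallis--Soudry \cite{GRS}, and the twisted descent to Jiang--Zhang \cite{JZ}. Lapid--Mao \cite{LM} used descent to obtain exact formulas for Whittaker coefficients. The use of a metaplectic $\SL_2$ in Section 5 follows \cite{GRS,JLS}. The limit in Proposition \ref{edge} is of the kind studied in \cite{HII,BP1}, and the use of Poincar\'e series in Section 7 is modelled on \cite[\S16]{SV}.

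Here is the plan. Section 2 concerns Fourier coefficients. In Section 3 we state the main theorem and the results that we quote. The residual representations are constructed in Section 4, and the composite of the two descents is computed in Section 5. In Section 6 we extract the period from it. Section 7 evaluates the local factors, and Section 8 concludes. Two analytic lemmas are proved in Appendix A.

\section*{Notation}

Let $F$ be a number field with adele ring $\A$, and fix a non-trivial character $\psi$ of $\A/F$. Put $[G]=G(F)\backslash G(\A)$. Connected groups carry Tamagawa measures. On $\Or(U)(\A)=\SO(U)(\A)\rtimes\mu_2(\A)$, and likewise locally, the factor $\mu_2$ has volume $1$. Inner products of cusp forms are Petersson products. Induction is normalized and is written $\Ind$, $\times$ or $\rtimes$. We write $\rho[s]=\rho\otimes|\det|^s$, and $\omega_\rho$ for the central character of $\rho$. Archimedean representations are smooth Fr\'echet representations of moderate growth.

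We denote by $S$ a finite set of places containing those above $2$ and $\infty$, so large that all the data in sight are unramified outside $S$. Automorphic forms are fixed by the standard compact subgroup $K^S$ unless stated otherwise. Partial $L$-functions are written $L^S$.

\section{Fourier coefficients on orthogonal groups}

\subsection{Bessel coefficients}
Let $U$ be an orthogonal space. We identify $\mathfrak{so}(U)$ with $\wedge^2U$, equipped with the form
\[
\langle a\wedge b,u\wedge v\rangle=\langle a,u\rangle\langle b,v\rangle-\langle a,v\rangle\langle b,u\rangle .
\]
For $\nu\in\wedge^2U$ put $\psi_\nu(\exp x)=\psi(\langle\nu,x\rangle)$. We often identify a unipotent group with its Lie algebra. For an isotropic subspace $Y$, let $P_Y$ be its stabilizer and $N_Y=Y\wedge Y^\perp$ the unipotent radical of $P_Y$. If $Y$ has an ordered basis, let $\cN_Y$ be the unipotent radical of the stabilizer of the corresponding complete flag.

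Let $X=\langle x_1,\dots,x_j\rangle$ and $X^*=\langle x_1^*,\dots,x_j^*\rangle$ be isotropic subspaces with dual bases, and let $e\perp X+X^*$ be anisotropic. A \emph{Bessel character} of $\cN_X$ is a character $\psi_\nu$ with
\[
\nu=\sum_{i<j}c_i\,x_i^*\wedge x_{i+1}+c_j\,x_j^*\wedge e,\qquad c_i\ne0 .
\]
It is fixed by $\SO(U')$, where $U'=(X+Fe+X^*)^\perp$. We write $D_j$ for the corresponding Fourier coefficient, viewed as a function on $[\SO(U')]$. At a finite place, $D_j$ denotes the twisted Jacquet functor. A statement such as $D_j=0$ refers to every $e$.

\begin{lemma}\label{orbits}
Let $j\ge1$, and let $Y$ be isotropic with $\psi_\nu$ trivial on $\cN_X\cap N_Y$. Then $Y$ is $\cN_X$-conjugate to $\langle x_1^*,\dots,x_k^*\rangle\oplus Y'$ with $Y'\subset Fe+U'$. If $Y'\not\subset U'$, then $k=j$.
\end{lemma}

\begin{proof}
By the Bruhat decomposition we may assume that $Y$ is spanned by $Y'$, by the $x_i$ with $i\in A$, and by the $x_i^*$ with $i\in C$, where $A\cap C=\emptyset$. The element $x_i\wedge x_{i+1}^*$ lies in $N_Y$ if $i\in A$ and $i+1\notin A$, and also if $i\notin C$ and $i+1\in C$. So $A$ is a final segment and $C$ is an initial segment. If $j\in A$, then $N_Y$ contains $x_j\wedge u$ for all $u\in Fe+U'$ orthogonal to $Y'$. This forces $e\in Y'$, which is absurd. Finally, if $j\notin C$, then $x_j\wedge Y'\subset N_Y$, so $Y'\perp e$.
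\end{proof}

The next lemma is a special case of the computation in \cite[Chapter 5]{GRS}.

\begin{lemma}\label{leibniz}
Over a $p$-adic field, let $\alpha=\chi\circ\det$ be a character of $\GL_b$, and let $\alpha^-$ be the character $\chi\circ\det$ of $\GL_{b-1}$. For $j\ge1$, the representation $D_j(\alpha\rtimes\Lambda)$ has a finite filtration whose pieces are, up to conjugation by $\Or(U')$,
\[
\alpha^-\rtimes D_{j-1}\Lambda\quad\text{and}\quad\alpha[\hf]\rtimes D_j\Lambda .
\]
A piece is omitted if the subspaces needed to define it do not exist.
\end{lemma}

\begin{proof}
Filter by orbits on the Grassmannian. Only the subspaces in Lemma \ref{orbits} can contribute. If $k\ge2$ or $Y'\not\subset U'$, then $\psi_\nu$ is non-trivial on a unipotent subgroup of $\GL(Y)$, namely $x_1\wedge x_2^*$ or $x_j\wedge Y'$, so there is no contribution. For $k=0,1$, integration along the orbit yields a representation induced from $P_{Y'}\subset\SO(U')$, with $D_{j-k}\Lambda$ on the orthogonal factor. The Jacobian on $\GL(Y')$ is $|\det|^{-j}$. With $u=\dim U$, the twist of $\chi$ is therefore
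\[
\frac{u-b-1}2-j-\frac{(u-2j-1)-(b-k)-1}2=\frac{1-k}2.\qedhere
\]
\end{proof}

\subsection{Elementary integrals}\label{elem}
We shall pass between Fourier coefficients by two standard operations. The first is \emph{exchange of roots} \cite[Lemma 7.1]{GRS}. Here two unipotent groups $A$ and $B$ are in perfect duality under the commutator, modulo a group $C$ over which one has already integrated. The coefficient along $AC$ is then the integral over $A(\A)$ of the coefficient along $BC$.

The second is \emph{unfolding}. One expands along a group $B$ which is abelian modulo $C$, and finds that the contributing characters form one orbit of a unipotent group $A(F)$, with stabilizer $A'(F)$. An integral over $[A]$ then becomes an integral over $[A']$ followed by one over $A'(\A)\backslash A(\A)$.

We call the non-compact integrals so obtained \emph{elementary}. Their domain is a closed subvariety of the space of characters of $B$, and translation by $B$ multiplies the integrand by these characters. This has three consequences.
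\begin{itemize}
\item An elementary integral over $F_S$ converges on all smooth functions of uniform moderate growth with the required left equivariance. It preserves this class of functions, and holomorphic dependence on parameters.
\item It is injective, by Fourier inversion.
\item For a $K^S$-invariant integrand evaluated at an $F_S$-point, the integral over $\A$ equals the integral over $F_S$.
\end{itemize}

\section{The Ichino--Ikeda conjecture}

\subsection{The main theorem}
Let $V=W\oplus Fe'$ with $\dim W\ge3$, and put $G=\SO(V)$ and $H=\SO(W)$. We distinguish two cases:
\begin{itemize}
\item \underline{Case I}: $\dim W=2n$. Put $d=d'=2n$ and $\Delta=\prod_{i=1}^n\zeta(2i)$.
\item \underline{Case II}: $\dim W=2n+1$. Put $d=2n$, $d'=2n+2$ and $\Delta=L(n+1,\chi_V)\prod_{i=1}^n\zeta(2i)$, where $\chi_V$ is the discriminant character.
\end{itemize}
Let $\Pi$ and $\Sigma$ be irreducible cuspidal representations of $\Or(V)(\A)$ and $\Or(W)(\A)$ which are tempered at all places. Their parameters
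\[
\tau=\tau_1\boxplus\dots\boxplus\tau_{l(\tau)}\quad\text{and}\quad\xi=\xi_1\boxplus\dots\boxplus\xi_{l(\xi)}
\]
are tempered representations of $\GL_{d'}(\A)$ and $\GL_d(\A)$. Each is a sum of distinct self-dual cuspidal representations. One parameter is symplectic and the other is orthogonal. The component groups $\mathcal S_\tau$ and $\mathcal S_\xi$ have orders $2^{l(\tau)}$ and $2^{l(\xi)}$. For a symplectic parameter put $(\Ad,\R)=(\Sym^2,\wedge^2)$, and for an orthogonal one put $(\Ad,\R)=(\wedge^2,\Sym^2)$. Using complete $L$-functions, set
\[
\cL=\Delta\cdot\frac{L(\hf,\tau\times\xi)}{L(1,\tau,\Ad)L(1,\xi,\Ad)},
\]
and let $\cL_v$ be its local factor. Factor the measure on $\Or(W)(\A)$ as $\prod dh_v$, with $K_v$ of volume $1$ for almost all $v$, and factor the inner products.

\begin{theorem}\label{main}
For $\su=\otimes\su_v\in\Pi$ and $\sv=\otimes\sv_v\in\Sigma$, we have
\[
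\Bigl|\int_{[\Or(W)]}\su(h)\overline{\sv(h)}\,dh\Bigr|^2
=\frac{2\,\cL}{|\mathcal S_\tau|\,|\mathcal S_\xi|}\prod_v\cL_v^{-1}\int_{\Or(W)(F_v)}\langle h_v\su_v,\su_v\rangle\overline{\langle h_v\sv_v,\sv_v\rangle}\,dh_v .
\]
\end{theorem}

The local integrals converge absolutely and almost all factors equal $1$, by \cite{II}. The factor $2$ reflects our measures, for which $[\Or(V)]$ and $[\Or(W)]$ have volume $1$.

\subsection{Results to be used}

\begin{theorem}[\cite{Art,CZ2,Ish,Shi}]\label{class}
A discrete automorphic representation of an orthogonal or special orthogonal group has an $A$-parameter. Up to outer automorphisms, this determines its infinitesimal character, and its Satake parameter at each place outside $S$ where it is unramified. If the parameter is generic, then all local components lie in the corresponding $L$-packets. In that case the multiplicity is one for $\SO(2k+1)$ and for $\Or(2k)$.
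\end{theorem}

The local exponents of a generic parameter are bounded by a constant $\vartheta<\hf$ depending only on the rank \cite{MS}. A standard module whose exponents are less than $\hf$ is irreducible, since its $L$-packet is generic \cite{MW3,Che}.

\begin{theorem}[\cite{AGRS,SZ,JSZ,Wa2,Luo,Che}]\label{lgp}
Over a local field of characteristic zero, Bessel functionals on pairs of irreducible representations are unique up to scalars. For a tempered irreducible $\sigma$, the members $\pi$ of a tempered $L$-packet of $G$ with $\Hom_H(\pi,\sigma)\ne0$ form at most one $\Or(V)$-orbit. The distinguished pair in a Vogan packet is given by the root numbers of \cite{GP}.
\end{theorem}

Let $G^\sharp=\SO(V)$ in Case I and $G^\sharp=\Or(V)$ in Case II. Over $F_v$, give $G$ the measure attached to $\psi_v$ and to a Chevalley form. The product of these measures is the Tamagawa measure, and $K^S\subset G(\A^S)$ has volume $1/\Delta^S$. Consider a family
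\[
\pi_y=\delta_1[iy_1]\times\dots\times\delta_p[iy_p]\rtimes\pi^\circ,\qquad y\in\mathbb R^p,
\]
of representations of $G^\sharp$ induced from discrete series, with $L$-parameters $\theta_y$. Let $l^\circ$ be the number of constituents of the parameter of $\pi^\circ$. Let $\mathfrak W$ be the group of signed permutations fixing $(\delta_1,\dots,\delta_p)$, where a sign change acts by the contragredient.

\begin{theorem}\label{planch}
For $\beta\in C_c^\infty(G(F_v))$ we have $\beta(1)=\int\tr\pi(\beta)\,d\mu(\pi)$. Near $y=0$, the family above contributes the measure
\[
\frac{|\gamma^*(0,\Ad\circ\theta_y,\psi_v)|}{2^{l^\circ}|\mathfrak W|}\prod_{i=1}^p\frac{dy_i}{2\pi},
\]
where $\gamma^*$ is the leading coefficient at $s=0$.
\end{theorem}

This is Harish-Chandra's Plancherel formula in the form predicted in \cite{HII}, where the archimedean case and general linear groups are treated. For the $\mu$-functions see \cite{CZ1,Ish}. The formal degrees are computed in \cite{ILM} for odd orthogonal groups and in \cite{BP2} for even ones. They pass to inner forms by the endoscopic character identities \cite{MR,Pen}, as in \cite[\S5]{ILM}.

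\section{Construction}

\subsection{The spaces}
Put $r=d+d'$, $m=d+1$ and $\ell=d'-1=r-m$. Let $U=Y\oplus W\oplus Y^*$, where $Y$ and $Y^*$ are isotropic with dual bases $y_i$ and $y_i^*$ ($1\le i\le r$). After scaling the form on $V$ we may take $e'=y_m-y_m^*$. Put
\begin{gather*}
e=y_m+y_m^*,\quad T=\langle y_1,\dots,y_d\rangle,\quad Y_0=\langle y_m,\dots,y_r\rangle,\quad X=\langle y_r^*,\dots,y_{m+1}^*\rangle,\\
U_0=Y_0\oplus W\oplus Y_0^*,\qquad V'=T\oplus V\oplus T^*,\\
\nu_0=\sum_{i<r}y_i^*\wedge y_{i+1},\qquad\nu=\nu_0+y_m\wedge y_{m+1}.
\end{gather*}
Then $\psi_\nu$ restricts to a Bessel character of $\cN_X$ attached to $e$, and to a Bessel character of $\cN_T\subset\SO(V')$ attached to $e'$. The group $\cN_T$ is always taken inside $\SO(V')$. We write $D$ for the coefficient $D_\ell$ attached to $e$. It takes forms on $\SO(U)$ to functions on $[\SO(V')]$, and forms on $\SO(U_0)$ to functions on $[G]$.

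Fix an irreducible cuspidal representation $\sigma$ of $H(\A)$ with parameter $\xi$. We realize $\tau$ and $\xi$ by Eisenstein series, and denote their Whittaker coefficients by $\lambda_\tau$ and $\lambda_\xi$. For cusp forms $\su$ on $G$ and $\sv$ on $H$, put $\cP(\su,\sv)=\int_{[H]}\su\bar\sv$.

\subsection{Zeta integrals}
Let $I_0(t)=\tau[t]\rtimes\sigma$, a representation of $\SO(U_0)$. Let $E(f,t)$ be the Eisenstein series and $M(t):I_0(t)\to I_0(-t)$ the standard intertwining operator. We factor $M(t)$ into local operators, normalized as usual outside $S$. Locally or globally, put
\[
\Phi_t(f)(g)=\int_{(\cN_X\cap P_{Y_0})\backslash\cN_X}\lambda_\tau(f(ng))\psi_\nu^{-1}(n)\,dn\in\sigma,
\]
with $\cN_X$ taken inside $\SO(U_0)$. Locally this is entire in $t$, by Lemma \ref{jacquet}. Let $\mathsf p$ be an $H$-invariant sesquilinear form on $\pi\times\sigma$, where $\pi$ is an irreducible representation of $G$. For a function $\phi:G\to\sigma$ with $\phi(hg)=\sigma(h)\phi(g)$, put
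\[
Z(\phi,\su)=\int_{H\backslash G}\overline{\mathsf p(g\su,\phi(g))}\,dg .
\]
Finally, let $b_\tau(t)=L(t+1,\tau\times\xi)L(2t+1,\tau,\R)$, and define $b_\xi$ symmetrically.

\begin{proposition}[\cite{GPSR}, {\cite[\S\S4--5]{JZ}}]\label{zeta}
Let $\theta$ be the parameter of $\pi$.
\begin{enumerate}[(i)]
\item If $\pi$ is cuspidal and $\mathsf p=\cP$, then $\langle DE(f,t),\su\rangle=Z(\Phi_t(f),\su)$ for $\Re t\gg0$.
\item Locally, $Z(\Phi_t(f),\su)$ continues meromorphically (see also \cite{Che}).
\item For unramified data, with the compact subgroups of volume $1$ and $\lambda_\tau(f(1))=\sv$,
\[
Z(\Phi_t(f),\su)=L_v(t+\hf,\tau\times\theta)\,b_{\tau,v}(t)^{-1}\,\overline{\mathsf p(\su,\sv)}.
\]
\item For unramified data with $\theta=\tau$, and $f\in\xi[z]\rtimes\pi$ with $\lambda_\xi(f(1))=\su$,
\[
\int_{N_T}\mathsf p\bigl(\lambda_\xi(f(wn)),\sv\bigr)\psi_\nu^{-1}(n)\,dn=L_v(z+\hf,\xi\times\xi)\,b_{\xi,v}(z)^{-1}\,\mathsf p(\su,\sv).
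\]
Here $w\in\SO(V')$ is the Weyl element exchanging $T$ and $T^*$ and fixing $V$.
\item If $L(\hf,\tau\times\xi)=0$, then $\cP$ vanishes on cusp forms with parameters $\tau$ and $\xi$.
\end{enumerate}
\end{proposition}

By (v), Theorem \ref{main} holds when the central value is zero. \emph{From now on we assume that $L(\hf,\tau\times\xi)\ne0$.}

\subsection{Residual representations}
List the $\xi_i$ and then the $\tau_j$ as $\rho_1,\rho_2,\dots$. Put $s_i^0=1$ if $\rho_i\subset\xi$ and $s_i^0=\hf$ if $\rho_i\subset\tau$. For a set $J$ of indices, write $\xi_J$ and $\tau_J$ for the corresponding parts of $\xi$ and $\tau$. Let $\cE_J$ be the space of values at $s^0$ of $\prod_{i\in J}(s_i-s_i^0)$ times the Eisenstein series attached to $(\times_{i\in J}\rho_i[s_i])\rtimes\sigma$. We write $\cE$ when $J$ contains all indices, and $\cE_0$ when $J$ consists of those of $\tau$. These two spaces live on $\SO(U)$ and $\SO(U_0)$.

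\begin{lemma}\label{residual}
The space $\cE_J$ is irreducible, and its local components are Langlands quotients. Its constant term along a maximal parabolic subgroup lies in a sum of representations $\mathcal A_{J\setminus J'}\rtimes\cE_{J'}$, where $\sigma$ may be replaced by an outer conjugate. Here $\mathcal A_{J\setminus J'}$ consists of the Eisenstein series on a general linear group attached to the $\rho_i[-s_i^0]$ with $i\in J\setminus J'$, in reverse order.
\end{lemma}

\begin{proof}
The local data are tempered and $s^0$ is dominant. So all normalized local operators are holomorphic at $s^0$, and the longest one is non-zero. The denominators of the normalizing factors are finite and non-zero at $s^0$. The numerators are products of the functions
\[
L(s_i\pm s_j,\rho_i\times\rho_j)\quad(i<j)\qquad\text{and}\qquad L(s_i,\rho_i\times\xi)L(2s_i,\rho_i,\R_\tau),
\]
where $\R_\tau$ is the representation $\R$ attached to $\tau$. By our assumption, those of the first kind are finite and non-zero at $s^0$, and those of the second kind have a simple pole at $s_i^0$. Hence the residue exists and is non-zero, and exactly the Weyl elements changing all signs contribute to its constant terms. This gives the last assertion. It also shows that all cuspidal exponents are negative, so $\cE_J$ is square-integrable. A semisimple quotient of a standard module is its Langlands quotient.
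\end{proof}

In particular, the constant term $\varphi_Y$ of $\varphi\in\cE$ along $P_Y$ lies in $(\tau[-\hf]\times\xi[-1])\rtimes\sigma$. The constant term along $P_T$ has a component $\varphi_T\in\xi[-1]\rtimes\cE_0$, and the map $\varphi\mapsto\varphi_T$ is non-zero.

\begin{proposition}\label{unram}
\begin{enumerate}[(i)]
\item We have $D_j\cE_J=0$ for $j>\ell$, and also for $j=\ell$ unless $\tau_J=\tau$.
\item For $v\notin S$, the irreducible spherical quotients of $D\cE_{0,v}$ and of $D\cE_v$ have the Satake parameters of $\tau$ and of $\xi\boxtimes S_2\boxplus\tau$ respectively. Both modules have finite length if $V$ and $W$ are split at $v$.
\item In Case II, $D_\ell\cE=0$ for every vector whose length is not in $\langle e,e\rangle F^{\times2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Group the Satake eigenvalues of $\xi_J$, of $\tau_J$ and of the rest of $\xi$ into mutually inverse pairs, as far as possible. Each pair gives a character of $\GL_3$, $\GL_2$ or $\GL_1$ respectively. Thus $\cE_{J,v}$ is a subquotient of $\alpha_1\times\dots\times\alpha_k\rtimes\Lambda$, where $\Lambda$ accounts for the remaining eigenvalues. Suppose that $D_j\Lambda=0$ for $j>j_0$. By Lemma \ref{leibniz}, $D_j\cE_{J,v}=0$ for $j>k+j_0$, and $D_{k+j_0}\cE_{J,v}$ is built from subquotients of
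\begin{equation}\label{top}
\alpha_1^-\times\dots\times\alpha_k^-\rtimes D_{j_0}\Lambda .
\end{equation}
For (i), choose $v$ where $W$ is split and all $\omega_{\rho_i}$ are trivial. For (ii) and (iii), we must also consider the places where the orthogonal parameter has determinant $\eta$, the unramified quadratic character. We view $\eta$ as a character of special orthogonal groups through the spinor norm.

$\bullet$ \underline{Case I}: If all eigenvalues are paired, take $\Lambda=\alpha\rtimes1$ with $\alpha$ one of the characters. Then $j_0=0$. Moreover $D_0\Lambda=\alpha^-\rtimes1$, because $\SO(2b-1)$ is transitive on each family of Lagrangian subspaces in dimension $2b$. If $\dim\xi_J$ is odd, take for $\Lambda$ the trivial representation of $\SO(2,2)$; again $j_0=0$. In both situations $k=n-1+\hf\dim\tau_J$. This proves (i), and (ii) at split places.

Now let $\det\xi_v=\eta$. Then $k=\ell$. For $\cE_0$, the representation $\Lambda$ is trivial on $\SO(2)$, and (ii) is clear. For $\cE$, it is the spherical representation of $\SO(4,2)$ with parameter $(1+\eta)\boxtimes S_3$. It is a quotient of $\eta[1]\rtimes1_{\SO(3,1)}$ and is invariant under twisting by $\eta$. By Lemma \ref{leibniz}, $D_2\Lambda=0$, and $D_1\Lambda$ is a subquotient of both characters $1$ and $\eta$ of $\SO(3)$. So $j_0=0$. The restriction of $\eta[1]\rtimes1$ to $\SO(5)$ is built from $\eta[\frac32]\rtimes1_{\SO(3)}$ and $C_c^\infty(\SO(4)\backslash\SO(5))$. A spherical quotient of the latter is a constituent of some $\chi\rtimes1_{\SO(3)}$ \cite{Sak}. Hence every spherical quotient of $D_0\Lambda$ has $|\cdot|^{\pm1/2}$ in its parameter. By twisting it also has $\eta|\cdot|^{\pm1/2}$. This proves (ii).

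$\bullet$ \underline{Case II}: For (i), $\Lambda$ is the trivial representation of $\SO(1)$ or $\SO(3)$, so $j_0=0$ and $k=n+\lfloor\hf\dim\tau_J\rfloor$. Now let $\tau_J=\tau$. If $\det\tau_v=1$, then \eqref{top} gives (ii), and it vanishes unless $U'$ is split. If $\det\tau_v=\eta$, then $k=\ell-1$, and $\Lambda$ is the spherical representation of $\SO(5)$ with parameter $(1+\eta)\boxtimes S_2$. It is a subquotient of $\eta[\hf]\rtimes1_{\SO(3)}$ and is invariant under twisting by $\eta$. So $j_0=1$, and $D_1\Lambda$ is a subquotient of both characters $1$ and $\eta$ of $\SO(2)$. This gives (ii), and it gives zero if $U'$ is split. Thus $D_\ell\cE\ne0$ forces $U'$ to have discriminant character $\chi_V$, which is (iii).
\end{proof}

\subsection{The descents}
Let $\Psi$ denote integration over $X\wedge T^*$, in the order described in the next proof.

\begin{proposition}\label{descent}
\begin{enumerate}[(i)]
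\item The space $D\cE_0$ consists of cusp forms with parameter $\tau$.
\item The space $D\cE$ is an admissible subspace of the discrete spectrum of $\SO(V')$. Each of its irreducible constituents embeds, by a constant term, in some $\xi_J[-\hf]\rtimes\pi^c$ with $\pi^c$ cuspidal.
\item For $\varphi\in\cE$, the constant term of $D\varphi$ along $P_T$ is $\Psi(D\varphi_T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We compute the constant term of $D\varphi$ along $P_Q$, for an isotropic subspace $Q\subset V'$, as in \cite[Theorem 7.2]{GRS}. Write $x_1,\dots,x_\ell$ for the basis of $X$ and put $x_{\ell+1}^*=e$. For $i=\ell,\dots,1$, exchange $x_i\wedge Q^*$ with $Q\wedge x_{i+1}^*$. After this, we integrate over all of $N_Q\subset\SO(U)$ except $Q\wedge x_1^*$. Expand along that group. A non-trivial character gives a coefficient of the same shape, with $\ell+1$ in place of $\ell$ and a hyperplane of $Q$ in place of $Q$. By induction it is expressed through coefficients $D_j$, with $j>\ell$, of constant terms of $\varphi$. These vanish by Lemma \ref{residual} and Proposition \ref{unram} (i). Therefore
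\[
(D\varphi)_{P_Q}(g)=\int_{(X\wedge Q^*)(\A)}D(\varphi_{P_Q})(xg)\,dx .
\]
Only the terms with $\tau_{J'}=\tau$ survive. This proves (iii). The same computation shows that $D\cE_0$ is cuspidal, and (i) follows from Proposition \ref{unram} (ii).

The Jacobian computed in Lemma \ref{leibniz} shifts the exponent on $\GL(Q)$ from $-1$ to $-\hf$. A function of uniform moderate growth is approximated by its constant terms \cite[I.2.10]{MW2}. So Langlands' criterion applies, by induction on the rank, and $D\varphi$ is square-integrable. At a split place the spherical Hecke algebra acts on it through a finite-dimensional quotient, so it lies in the discrete spectrum. Admissibility follows from Theorem \ref{class} and Harish-Chandra's finiteness theorem.
\end{proof}

\section{The composite of the two descents}

Fix a cusp form $\sv$ on $H$ with parameter $\xi$, not necessarily in $\sigma$. For $\varphi\in\cE$ and a unipotent group $C$ normalized by $H$, put
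\[
\varphi^{C,\nu}(g)=\int_{[H]}\int_{[C]}\varphi(chg)\psi_\nu^{-1}(c)\overline{\sv(h)}\,dc\,dh .
\]
The operations below commute with the integration over $[H]$. We wish to compute
\[
B(\varphi,\sv)=\varphi^{\cN_T\cN_X,\nu},
\]
which is the Bessel period of $D\varphi$ against $\sv$. Let $\lambda$ be the Whittaker coefficient on $\tau[-\hf]\times\xi[-1]$, and let $I(t)=(\tau[-\hf]\times\xi[-1])[t]\rtimes\sigma$. For $g\in\SO(U)(F_S)$ put
\[
\widetilde\Phi(\varphi,\sv)(g)=\int_{((\cN_X\cap P_Y)\backslash\cN_X)(F_S)}\langle\lambda(\varphi_Y(ng)),\sv\rangle\psi_\nu^{-1}(n)\,dn .
\]
This is defined by continuation from $I(t)$ to $t=0$, using Lemma \ref{jacquet}.

In Case I, let $\epsilon\in\SO(V')(F)$ act by $-1$ on $T+Fe'+T^*$ and by a reflection on $W$. Put $\sv^\epsilon(h)=\sv(\epsilon h\epsilon)$. In Case II, let $\epsilon\in\mu_2(F_S)$ act by scalars on $Y+Y^*$ and trivially on $W$.

\begin{proposition}\label{composite}
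For $g\in\SO(U)(F_S)$ we have
\begin{align*}
B(\varphi,\sv)(g)&=\widetilde\Phi(\varphi,\sv)(g)+\widetilde\Phi(\varphi,\sv^\epsilon)(\epsilon g)&&\text{in Case I},\\
\sum_{\epsilon\in\mu_2(F_S)}\omega_\tau(\epsilon)B(\varphi,\sv)(\epsilon g)&=2\,\widetilde\Phi(\varphi,\sv)(g)&&\text{in Case II}.
\end{align*}
\end{proposition}

For $k\in\{-1,0,1\}$, grade $U$ by giving $y_i$ the weight $r+1-2i+k$, $y_i^*$ the opposite weight, and $W$ the weight $0$. Let $\cG_k$ be the part of $\wedge^2U$ of weight at least $2$. In Case I put $\nu^{(c)}=\nu+(c-\hf)\,y_d^*\wedge e$ for $c\in F$.

\begin{lemma}\label{unfold}
The coefficient $\varphi^{\cG_1,\nu_0}$ is obtained from $\varphi^{\cN_Y,\nu_0}$ by elementary integrals, whose variables make up $(\cG_1\cap\cN_Y)\backslash\cG_1$. In Case I the same holds for $\varphi^{\cG_1,\nu}$, while $\varphi^{\cG_1,\nu^{(c)}}=0$ for $c\ne\pm\hf$.
\end{lemma}

\begin{proof}
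Let $U_{(i)}$ be the orthogonal complement of $y_1,y_1^*,\dots,y_i,y_i^*$. For $i=1,\dots,r$ in turn, expand along $y_i\wedge U_{(i)}$, whose characters are indexed by vectors $u\in U_{(i)}(F)$. At this stage the remaining compact integration is over the stabilizer in $\cG_1$ of the flag of $y_1,\dots,y_i$. It forces $u-y_{i+1}$ to have weight at least that of $y_i$, where $y_{r+1}=0$.

For $i\le r/2$, this means that $u\in y_{i+1}+\langle y_j^*:j\ge r+2-i\rangle$. These vectors form one orbit under the elements $y_{i+1}^*\wedge y_j^*$ of $\cG_1$.

For $r/2<i<r$, it means that $u\in y_{i+1}+W+\langle y_j^*:j>i\rangle$. An anisotropic $u$ gives a coefficient $D_i$, which vanishes as $i>\ell$. The isotropic $u$ form one orbit under $y_{i+1}^*\wedge(W+\langle y_j^*:j>i\rangle)\subset\cG_1$. In both ranges we unfold to $u=y_{i+1}$.

For $i=r$ we have $u\in W$, and $u=0$ gives $\varphi^{\cN_Y,\nu_0}$. If $u\ne0$, further expansion leads either to some $D_j$ with $j\ge r$, or to a constant term along $P_Q$ with $\dim Q>r$. The latter vanishes because $\sigma$ is cuspidal.

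Finally, for $\nu^{(c)}$ the vectors at step $i=d$ lie in $\hf e'+ce+X$ and have length $2c^2-\hf$. In Case I we have $d>\ell$, so they contribute only if $c=\pm\hf$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{composite}]
Let $\cG=\cG_1$ in Case I and $\cG=\cG_{-1}$ in Case II. In both cases $y_i$ has weight $2(m-i)$. Denote by $(i,j)$ the line in
\[
(X+Fe+X^*)\wedge(T+Fe'+T^*)
\]
formed from the vectors of weights $2i$ and $2j$, where $|i|\le\ell$ and $|j|\le d$. The groups $\cN_T\cN_X$ and $\cG$ differ only in these lines. The first contains those with $i\ge1$, and the second those with $i+j\ge1$.

For $s=\dots,-1,0$ in increasing order, exchange the lines with $i\ge1$, $i+j=s$ against the lines with $i\le0$, $i+j=1-s$. Before this step, the Lie algebra is the sum of the part of $\cN_T\cN_X$ of weight at least $2s$ and the part of $\wedge^2U$ of weight at least $4-2s$. The line $(i,j)$ pairs non-trivially exactly with $(1-i,-j)$ and $(-i,1-j)$, so the pairing matrix is bidiagonal. It is square and invertible, except in Case I for $s=0$, where it has size $\ell\times(\ell+1)$. There we leave out the line $(0,1)=e\wedge y_d$ and expand along it afterwards.

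$\bullet$ \underline{Case I}: We have written $B(\varphi,\sv)$ as an iterated elementary integral of $\sum_c\varphi^{\cG_1,\nu^{(c)}}$. By Lemma \ref{unfold} only $c=\pm\hf$ contribute. We have $\nu^{(1/2)}=\nu$ and $\nu^{(-1/2)}=\Ad(\epsilon)\nu$. Thus $B(\varphi,\sv)$ is the sum of an iterated elementary integral of $\varphi^{\cN_Y,\nu_0}$ and its conjugate by $\epsilon$.

$\bullet$ \underline{Case II}: We have reached $\varphi^{\cG_{-1},\nu}$. The centralizer in $\SO(Y+Y^*)$ of $\nu_0$ and of the grading with $k=0$ is a group $\SL_2$. Its root lines $E\subset\wedge^2Y$ and $E^*\subset\wedge^2Y^*$ are spanned by $\sum_i(-1)^iy_i\wedge y_{r+1-i}$ and by the corresponding sum in the $y_i^*$. The part of weight $1$ is $L\oplus L^*$, where $L=W\wedge y_m$ and $L^*=W\wedge y_{m+1}^*$. We make two more exchanges.
\begin{enumerate}[(a)]
\item Exchange a complement of $E^*$ in $\langle y_i^*\wedge y_j^*:i+j=r+1\rangle$ with $\langle y_i\wedge y_j:i+j=r\rangle$. This leads from $\cG_{-1}$ to $\cG_0L^*E^*$.
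\item Exchange $\langle y_i^*\wedge y_j^*:i+j=r+2\rangle$ with a complement of $E$ in $\langle y_i\wedge y_j:i+j=r+1\rangle$. This leads from $\cG_0LE$ to $\cG_1$, where Lemma \ref{unfold} applies.
\end{enumerate}
It remains to pass from $\cG_0L^*E^*$ to $\cG_0LE$. The group $\cG_0LL^*$ maps onto a Heisenberg group. Integrate $\varphi$ over $[\cG_0LL^*]$ against the conjugate of a theta function for $\widetilde{\SL}_2\times H$, and then over $[H]$ against $\bar\sv$. As $\dim W$ is odd, we get a genuine function $\mathcal F$ on $\SL_2(F)\backslash\widetilde{\SL}_2(\A)$.

Unfolding the theta function shows the following. The $a$-th Fourier coefficient $\mathcal F_a$ along $E^*$ is the integral over $L(\A)$, against a Schwartz function, of the coefficient of $\varphi$ for $\cG_0L^*E^*$ and $\nu_0+a\,y_m\wedge y_{m+1}$. The constant term $\mathcal F_E$ along $E$ is likewise an integral over $L^*(\A)$ of $\varphi^{\cG_0LE,\nu_0}$.

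For $a\ne0$, the exchanges above apply with $e$ replaced by $ay_m+y_m^*$. So Proposition \ref{unram} (iii) gives $\mathcal F_a=0$ unless $a$ is a square. The scalar $z\in\GL(Y)$ acts on $\mathcal F_E$ by a character of absolute value $|z|^\kappa$, where
\[
\kappa=\frac{r(\dim W+r-1)}2-d-\frac{d'}2-\frac{r\dim W}2-\frac{r(r-2)}2+\frac{\dim W}2=\frac12 .
\]
The first three terms come from $\varphi_Y$, the next two from the Jacobian, and the last from the Weil representation. Hence $\mathcal F$ lies in the discrete spectrum. By \cite{GPS} it is a unary theta series $\sum_{x\in F}\omega(g)\mathsf s(x)$, with $\mathsf s$ standard outside $S$. For such a series $\mathcal F_1(1)=\mathsf s(1)+\mathsf s(-1)$, while the Jacquet integral of $\mathcal F_E$ over $E^*(F_S)$ equals
\[
\int_{F_S}\int_{F_S}\mathsf s(x)\psi\bigl(y(x^2-1)\bigr)\,dx\,dy=\sum_{\epsilon\in\mu_2(F_S)}\mathsf s(\epsilon),
\]
since $|2|_S=1$. So twice this Jacquet integral is the sum of the translates of $\mathcal F_1$ by $\mu_2(F_S)$, twisted by the character through which the centre acts on constant terms. These constant terms are not identically zero, by the injectivity in \S\ref{elem}. In terms of $\varphi$, the character is therefore the one by which $\epsilon$ acts on $\varphi_Y$, namely $\omega_\tau$. As the Schwartz function on $L(F_S)$ is arbitrary, we conclude that
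\[
\sum_\epsilon\omega_\tau(\epsilon)\varphi^{\cG_0L^*E^*,\nu}(\epsilon g)=2\int_{(L^*E^*)(F_S)}\varphi^{\cG_0LE,\nu_0}(ng)\psi_\nu^{-1}(n)\,dn .
\]
The integrand lies in the tensor product of the Weil representation with a principal series of $\widetilde{\SL}_2$, and the integral over $E^*$ is the Jacquet integral on the second factor.

In both cases we have obtained the asserted identity, with $\widetilde\Phi$ replaced by an iterated integral over $F_S$ of $\varphi^{\cN_Y,\nu_0}=\langle\lambda(\varphi_Y),\sv\rangle$. Apply the same iterated integral to a holomorphic section of $I(t)$. The result is entire in $t$, by \S\ref{elem} and the holomorphy of rank one Jacquet integrals. For $\Re t\gg0$ everything converges absolutely, and the variables make up $(\cN_X\cap P_Y)\backslash\cN_X$. So the iterated integral is $\widetilde\Phi$.
\end{proof}

\section{Extracting the period}

For $\varphi_0\in\cE_0$, the constant term along $P_{Y_0}$ lies in $I_0(-\hf)$. Let $\Phi(\varphi_0)$ be the result of applying to it the integral $\Phi_{-1/2}$ over $F_S$. We restrict the elements $\epsilon$ to $U_0$.

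\begin{proposition}\label{star}
Put $c_\xi=2^{l(\xi)}L^S(1,\xi,\Ad)$. For $\varphi_0\in\cE_0$ we have
\begin{align*}
c_\xi\,\cP(D\varphi_0,\sv)&=\langle\Phi(\varphi_0)(1),\sv\rangle+\langle\Phi(\varphi_0)(\epsilon),\sv^\epsilon\rangle&&\text{in Case I},\\
c_\xi\sum_{\epsilon\in\mu_2(F_S)}\omega_\tau(\epsilon)\cP(D(\epsilon\varphi_0),\sv)&=2\,\langle\Phi(\varphi_0)(1),\sv\rangle&&\text{in Case II}.
\end{align*}
\end{proposition}

We deduce this from Proposition \ref{composite} by taking leading terms at infinity. The following lemma will show that the unknown part of $D\cE$ has no leading term.

\begin{lemma}\label{double}
Let $\pi'$ be an irreducible representation of $\SO(V')(\A)$ which is unramified outside $S$, with the Satake parameters of $\xi\boxtimes S_2\boxplus\tau$. Suppose that it embeds in $\xi_J[-\hf]\rtimes\pi^c$, with $\pi^c$ cuspidal and $\xi_J\ne\xi$. Then for some $v\in S$, the representation $\pi'_v$ embeds in no representation $\xi_v[-\hf]\rtimes\Lambda$.
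\end{lemma}

\begin{proof}
Choose a cuspidal constituent $\rho$ of $\xi$ outside $\xi_J$. Let $\mathcal M(s)$ be the standard intertwining operator on $\rho[s]\rtimes\pi'$. Factor it using the global embedding. The factors coming from general linear groups are holomorphic at $s=\hf$ \cite{MW1}. The factor for $\rho[s]\rtimes\pi^c$ has at most a simple pole \cite[IV.1.11]{MW2}. So $\mathcal M(s)$ has at most a simple pole at $\hf$.

On the other hand, on $K^S$-fixed vectors,
\[
\mathcal M(s)=\frac{L^S(s-\hf,\rho\times\xi)L^S(s,\rho\times\tau)L^S(2s,\rho,\R)}{L^S(s+\frac32,\rho\times\xi)L^S(s+1,\rho\times\tau)L^S(2s+1,\rho,\R)}\bigotimes_{v\in S}\mathcal M_v(s).
\]
Suppose that $\pi'_v\subset\xi_v[-\hf]\rtimes\Lambda$. Write $\mathcal M_v=\mathcal M''\mathcal M'$, where $\mathcal M''$ is the last step, which exchanges $\xi_v[-\hf]$ and $\rho_v[-s]$. It is $L_v(s-\hf,\rho\times\xi)$ times an operator that is holomorphic and invertible at $\hf$, since $\xi_v$ and $\rho_v$ are tempered. The operator $\mathcal M'$ does not vanish at $\hf$ on $\rho_v[s]\rtimes\pi'_v$. Indeed, if $f$ has compact support in the big cell, then one value of $\mathcal M'f$ is the integral of $f(wn)(1)$ over a subgroup of the unipotent radical, and this can be made a non-zero constant. So $\mathcal M_v$ has a pole of order at least that of $L_v(s-\hf,\rho\times\xi)$.

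The complete function $L(s-\hf,\rho\times\xi)$ and the function $L^S(2s,\rho,\R)$ both have a pole at $\hf$, and the other factors are finite and non-zero. So if such an embedding existed at every $v\in S$, then $\mathcal M(s)$ would have a pole of order at least two.
\end{proof}

\begin{proof}[Proof of Proposition \ref{star}]
Let $a\in F_S^\times$ act on $T$ by scalars. Let $\omega(a)$ be the value at $a$ of the central character of $\delta^{1/2}\xi[-\hf]$, where $\delta$ is the modulus of $P_T\subset\SO(V')$. For a function $\mathcal B$ put
\[
\mathcal B^\infty=\lim_{a\to0}\omega(a)^{-1}\mathcal B(a),
\]
the limit being taken at the places of $S$ one after another. Let $\varphi\in\cE$ be $K$-finite.

\emph{Step 1: the Eulerian side.} Let $\mathbf J$ be the vector-valued integral of Lemma \ref{jacquet}. Since $a$ normalizes $\cN_X$ and fixes its character,
\[
\widetilde\Phi(\varphi,\sv)(a)=|\det a|^{-\ell}\delta_{P_Y}^{1/2}(a)\,\langle\lambda(a\,\mathbf J_0(\varphi_Y)),\sv\rangle .
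\]
On sections of $\tau[-\hf]\times\xi[-1]$ supported in the big cell, $\lambda$ is $L^S(\frac32,\tau\times\xi)^{-1}$ times the Jacquet integral over $F_S$. The global intertwining operator $M^{\GL}$ to $\xi[-1]\times\tau[-\hf]$ is $L^S(\hf,\tau\times\xi)/L^S(\frac32,\tau\times\xi)$ times the operator over $F_S$. By Lemma \ref{leading}, the leading term of $\lambda\circ a$ is therefore
\[
L^S(\hf,\tau\times\xi)^{-1}(\lambda_\xi\otimes\lambda_\tau)\circ M^{\GL}.
\]
Apply this functional to $\mathbf J_t$. For $\Re t\gg0$ the integral splits into the one defining $\Phi$, followed by $\Psi$. By continuation this remains true at $t=0$. Since $M^{\GL}\varphi_Y$ is the constant term of $\varphi_T$, we get
\begin{equation}\label{limit1}
\widetilde\Phi(\varphi,\sv)^\infty=L^S(\hf,\tau\times\xi)^{-1}\,\Psi\bigl[g\mapsto\langle\Phi(\lambda_\xi\varphi_T(g))(1),\sv\rangle\bigr].
\end{equation}

\emph{Step 2: the residual part of $D\varphi$.} Let $\mathcal C$ be the space of cusp forms on $G$ with parameter $\tau$. It is tempered and of finite length. As in Lemma \ref{residual}, the Eisenstein series attached to $\xi[z]\rtimes\mathcal C$ have a pole of order $l(\xi)$ at $z=\hf$. Their leading terms form a square-integrable space $\mathcal R$, whose constant terms along $P_T$ fill the socle of $\xi[-\hf]\rtimes\mathcal C$. Since $D\cE$ is semisimple, we can write
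\[
D\varphi=\mathcal F+\mathcal F',\qquad\mathcal F\in\mathcal R,\quad\mathcal F'_{P_T}=0 .
\]
Let $\mathcal F$ come from the section $f$. Then $\mathcal F_{P_T}$ is the local intertwining integral of $f$ times the leading coefficient of $L^S(z,\xi\times\tau)L^S(2z,\xi,\R)/b^S_\xi(z)$. If $f$ is supported in the big cell, the Bessel period $B(\mathcal F)$ of $\mathcal F$ against $\sv$ unfolds to an integral over $N_T(\A)$. By Proposition \ref{zeta} (iv), it is the integral over $N_T(F_S)$ times the leading coefficient of $L^S(z+\hf,\xi\times\xi)/b_\xi^S(z)$. Now
\[
\lim_{z\to1/2}\frac{L^S(z+\hf,\xi\times\xi)}{L^S(2z,\xi,\R)}=c_\xi .
\]
So Lemma \ref{leading} and Proposition \ref{descent} (iii) give, for every $f$,
\begin{equation}\label{limit2}
B(\mathcal F)^\infty=\frac{c_\xi}{L^S(\hf,\tau\times\xi)}\,\Psi\bigl[g\mapsto\cP(D\lambda_\xi\varphi_T(g),\sv)\bigr].
\end{equation}

\emph{Step 3: the remaining part.} By Proposition \ref{composite} and the first two steps, the limit $B(\mathcal F')^\infty$ exists. In Case II this refers to the sum over $\epsilon$; here we enlarge the space of the $\mathcal F'$ to the tuples formed from the $\epsilon\varphi$, on which $\SO(V')$ acts through the corresponding conjugations. By \eqref{limit1} and \eqref{limit2}, the limit factors through a $P_T$-module on which $N_T$ acts trivially and $\GL(T)$ acts by a multiple of $\delta^{1/2}\xi[-\hf]$.

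The $\mathcal F'$ form a semisimple module. If the limit were non-zero on an irreducible summand $\pi'$, then Frobenius reciprocity would embed $\pi'_v$ in some $\xi_v[-\hf]\rtimes\Lambda$ for every $v\in S$. But $\pi'$ has no constant term along $P_T$. This contradicts Lemma \ref{double}, by Propositions \ref{unram} (ii) and \ref{descent} (ii). Hence $B(\mathcal F')^\infty=0$.

Now take limits in Proposition \ref{composite}. We obtain the desired identities for $\varphi_0=\lambda_\xi\varphi_T(g)$, after applying $\Psi$. By continuity they hold for all smooth $\varphi$, and hence for all translates. The operator $\Psi$ is injective by \S\ref{elem}, and the vectors $\lambda_\xi\varphi_T(1)$ span a dense subspace of the irreducible space $\cE_0$. The proposition follows.
\end{proof}

\section{The local identity}

In this section all groups are taken over $F_S$, except in the proof of Proposition \ref{gamma}.

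\subsection{The spectral expansion}
For a tempered representation $\pi$ of $G$, put
\[
\alpha(\su,\sv;\su',\sv')=\int_H\langle h\su,\su'\rangle\overline{\langle h\sv,\sv'\rangle}\,dh .
\]
For irreducible $\pi$ and $\sv,\sv'\in\sigma$, this equals $\mathsf p(\su,\sv)\overline{\mathsf p(\su',\sv')}$ for an invariant form $\mathsf p$. Let $\mathscr S$ be the space of smooth functions $\phi:G\to\sigma$ with $\phi(hg)=\sigma(h)\phi(g)$, whose derivatives all decay like a fixed large power of $\|g^{-1}e'\|^{-1}$. Put
\[
J_\pi(\phi,\sv)=\sum_\su\mathsf p(\su,\sv)Z(\phi,\su),
\]
where $\su$ runs over an orthonormal basis. Extend $J_\pi$ additively in $\pi$, and extend it to all $\sv$ by orthogonal projection to $\sigma$. It is an integral over $H$ of the character of $\pi$ against a tempered matrix coefficient. So it is continuous and rapidly decreasing on the families $\pi_y$, and
\begin{equation}\label{inversion}
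\langle\phi(1),\sv\rangle=\int J_\pi(\phi,\sv)\,d\mu(\pi).
\end{equation}
This is the Plancherel formula for $L^2(H\backslash G,\sigma)$; see \cite[\S\S6.2--6.3]{SV} and \cite{Wa2,Luo}.

Let $\phi\in\mathscr S$ have compact support modulo $H$. The orbit of $Y_0$ under $\cN_XG$ is open, with stabilizer $(\cN_X\cap P_{Y_0})H$. So there is an entire family $f_t\in I_0(t)$, supported on this orbit, with $\Phi_t(f_t)=\phi$. Put
\[
\phi_t=\Phi_{-t}(M(t)f_t).
\]
This is meromorphic in $t$ and holomorphic for $\Re t>0$. For $\Re t\ll0$, away from the poles, it lies in $\mathscr S$. Indeed, a section of $I_0(-t)$ is then bounded by a large negative power of the norm of the Pl\"ucker vector of $g^{-1}Y_0$, and on the open orbit this norm dominates the coordinates.

For generic $t$ the representation $I_0(t)$ is irreducible. By Theorem \ref{lgp} and Proposition \ref{zeta} (ii), the non-zero forms $Z\circ\Phi_{-t}\circ M(t)$ and $Z\circ\Phi_t$ are proportional. So for every irreducible $\pi$ with $\Hom_H(\pi,\sigma)\ne0$ there is a non-zero meromorphic function $\mathsf m(t,\pi)$ with
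\begin{equation}\label{mult}
Z(\phi_t,\su)=\mathsf m(t,\pi)Z(\phi,\su).
\end{equation}
It is a product of local factors, which are rational in $q_v^{-t}$ at finite places. It is unchanged when $\pi$ is conjugated by $\Or(V)$; in Case II one sees this by translating sections by $\epsilon$. If $\theta$ is the parameter of $\pi$, put
\[
\Gamma(t,\theta)=\prod_{v\in S}\frac{\gamma_v(t+\hf,\tau\times\theta,\psi)}{\gamma_v(t,\tau\times\xi,\psi)\gamma_v(2t,\tau,\R,\psi)},\qquad c_S(t,\pi)=\frac{\mathsf m(t,\pi)}{\Gamma(t,\theta)}.
\]

\subsection{Determination of the factor}

\begin{proposition}\label{gamma}
\begin{enumerate}[(i)]
\item Let $\pi$ be a cuspidal representation of $G(\A)$, unramified outside $S$, with generic parameter and with $\cP\ne0$ on $\pi\times\sigma$. Then $c_S(t,\pi_S)=1$.
\item For every irreducible tempered $\pi$ with $\alpha\ne0$ on $\pi\times\sigma$, the function $c_S(t,\pi)$ is a non-zero constant.
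\end{enumerate}
\end{proposition}

\begin{proof}
For (i), apply Proposition \ref{zeta} to both sides of $E(f,t)=E(M(t)f,-t)$. This gives
\[
L^S(t+\hf,\tau\times\theta)=\frac{L^S(t,\tau\times\xi)L^S(2t,\tau,\R)}{b^S_\tau(-t)}\,L^S(\hf-t,\tau\times\theta)\,\mathsf m(t,\pi_S).
\]
The global functional equations now give (i).

For (ii) we use Poincar\'e series and three distinct places $v_0,v_1,v_2\notin S$, with $V$ and $W$ split at $v_0$. For $v\notin S$, let $\phi_v^0$ be the function supported on $H(F_v)K_v$ whose value on $K_v$ is the spherical vector. We modify it at the three places.
\begin{itemize}
\item At $v_0$, take a discrete parameter for $G$ which is a sum of tamely ramified irreducible representations of the Weil group of even dimension. Its packet is supercuspidal. As $\xi_{v_0}$ is unramified and the conductors are even, Theorem \ref{lgp} gives a member $\pi^0$ with $\Hom_H(\pi^0,\sigma_{v_0})\ne0$. We take a non-zero compactly supported $\pi^0$-isotypic function.
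\item At $v_1$, apply to $\phi^0_{v_1}$ the Hecke operator with Satake transform $\prod_{i\ne j}(z_i-q_{v_1}z_j)$, where the $z_i$ are the Satake eigenvalues. It kills all representations with non-generic parameter, and no tempered representation.
\item At $v_2$, restrict $\phi^0_{v_2}$ to $H(F_{v_2})K(j)$, where $K(j)$ is the $j$-th congruence subgroup.
\end{itemize}
For $\phi\in\mathscr S$, let $\phi^{(j)}$ be its product with these functions, and put
\[
\Theta_j(\phi)(g)=\sum_{\gamma\in H(F)\backslash G(F)}\phi^{(j)}(\gamma g)(1).
\]
This is a cuspidal function, and $\langle\Theta_j(\phi),\su\rangle=Z(\phi^{(j)},\su)$. So each of its constituents $\pi$ has generic parameter and non-zero period, satisfies $\pi_{v_0}=\pi^0$, and is unramified outside $S\cup\{v_0,v_2\}$. By (i) for this larger set, the function
\begin{equation}\label{periodic}
c_S(t,\pi_S)\,c_{v_0}(t,\pi^0)\quad\text{has period}\quad2\pi i/\log q_{v_2}.
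\end{equation}

We transfer \eqref{periodic} to the tempered spectrum. Unfold one series in $\langle\Theta_j(\phi),\Theta_j(\phi')\rangle$. A term with $\gamma\notin H(F)$ vanishes at any given point once $j$ is large, since $\gamma^{-1}e'\ne e'$. By dominated convergence, there are constants $C_j>0$ such that
\begin{equation}\label{gram}
C_j\langle\Theta_j(\phi),\Theta_j(\phi')\rangle\longrightarrow\langle\phi,\phi'\rangle_{L^2(H\backslash G,\sigma)}\qquad(\phi,\phi'\in\mathscr S).
\end{equation}
Let $\mathcal Z$ be the set of irreducible unitary representations of $G(F_S)$ whose parameters have exponents at most $\vartheta$. These are constituents of representations $\pi_y$ with $|\Im y_i|\le\vartheta$. All constituents of such a $\pi_y$ have parameter $\theta_y$, because the standard modules are irreducible. By the description of limits in the unitary dual \cite{Mil,Tad}, the set $\mathcal Z$ is closed, and the parameter is continuous on it. By the Dauns--Hofmann theorem, bounded continuous functions of the parameter are multipliers of the quotient of $C^*(G(F_S))$ with spectrum $\mathcal Z$. Hence \eqref{gram} remains true after applying such functions to the vectors.

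Take $t_1-t_2=2\pi i/\log q_{v_2}$, with $\Re t_1\ll0$ and $\Re t_1\notin\frac14\mathbb Z$. For compactly supported $\phi$, \eqref{mult} and \eqref{periodic} show that the two vectors
\[
c_{v_0}(t_k,\pi^0)\,\Gamma(t_k,\cdot)^{-1}\,\Theta_j(\phi_{t_k}),\qquad k=1,2,
\]
agree after multiplication by any compactly supported continuous function of the parameter. In the limit the same relation holds in $L^2(H\backslash G,\sigma)$. So \eqref{periodic} holds for almost all tempered $\pi$ with $\alpha\ne0$. It then holds for all of them, by the continuity of $J_\pi$.

Now let the residue characteristic of $v_2$ vary. A meromorphic function with two incommensurable periods on one line is constant. So $c_S(t,\pi)c_{v_0}(t,\pi^0)$ is constant, and $c_S(t,\pi)$ has period $2\pi i/\log q_{v_0}$. Varying $v_0$ proves (ii).
\end{proof}

\subsection{The limit at $t=\hf$}
Put $J_\tau=\sum_\pi J_\pi$, where $\pi$ runs over the $L$-packet of $\tau_S$ on $G^\sharp$, restricted to $G$. By Theorem \ref{lgp}, the constant $c_S(t,\pi)$ takes a single value $c_\sigma\ne0$ on all constituents with $\alpha\ne0$. If there are none, put $c_\sigma=1$.

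\begin{proposition}\label{edge}
We have $\langle\phi_{1/2}(1),\sv\rangle=\pm c_\sigma J_\tau(\phi,\sv)$, with a sign independent of $\phi$ and $\sv$.
\end{proposition}

\begin{proof}
Fix $t_1\ll0$ outside $\frac14\mathbb Z$. The function $\mathcal J(\pi)=\Gamma(t_1,\theta)^{-1}J_\pi(\phi_{t_1},\sv)$ is continuous and rapidly decreasing. By \eqref{inversion}, \eqref{mult} and Proposition \ref{gamma},
\[
\langle\phi_t(1),\sv\rangle=\int\Gamma(t,\theta)\mathcal J(\pi)\,d\mu(\pi)
\]
for $\Re t\ll0$. As $\tau$ and $\theta$ are tempered, this continues to $\Re t<\hf$. Put $t=\hf-x$ with $x>0$ small. Then $\Gamma(t,\theta)$ is real, with constant sign on each family, and $\gamma_v(\hf,\tau\times\xi,\psi)=\pm1$. So it suffices to show, at each place $v$, that the positive measures
\begin{equation}\label{measure}
\Bigl|\frac{\gamma_v(2x,\tau,\R,\psi)}{\gamma_v(x,\tau\times\theta,\psi)}\Bigr|\,d\mu(\pi)
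\end{equation}
tend, as $x\to0$, to the counting measure on the induced representations with parameter $\tau_v$.

We work near $y=0$ in a family $\pi_y$. Let $\mathsf K$ be the identity component of a maximal compact subgroup of the centralizer of $\theta_0$. It is a product of special orthogonal, symplectic and unitary groups, and $y$ runs over its Cartan subalgebra. It acts on the space $\mathcal V=\Hom(\tau_v,\theta_0)$ of intertwining maps between the parameters. Let $q$ be the multiplicity of the trivial representation in $\R\circ\tau_v$. By Theorem \ref{planch}, up to a factor $1+O(x+|y|)$, the measure \eqref{measure} equals
\[
\Bigl|\frac{\gamma^*(0,\R\circ\tau_v)\,\gamma^*(0,\Ad\circ\theta_0)}{\gamma^*(0,\tau_v\otimes\theta_0)}\Bigr|\cdot\frac{(2x)^q}{2^{l^\circ}|\mathfrak W|}\cdot\frac{\prod_{\alpha}|\alpha(y)|}{|\det(x+iy\mid\mathcal V)|}\prod_i\frac{dy_i}{2\pi},
\]
where $\alpha$ runs over the roots of $\mathsf K$. By the Weyl integration formula, the part after the first factor is, to the same accuracy, the measure
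\begin{equation}\label{molien}
\frac{|W(\mathsf K)|}{2^{l^\circ}|\mathfrak W|}\,(2x)^q\det(1-e^{-x}k\mid\mathcal V)^{-1}dk
\end{equation}
near $k=1$, where $W(\mathsf K)$ is the Weyl group. This measure is positive. Its integral over $\mathsf K$ is given by the Hilbert series of $\mathbb C[\mathcal V]^{\mathsf K}$ at $z=e^{-x}$.

By classical invariant theory, this ring is finite over the ring generated by the $q$ quadratic contractions. They are algebraically independent only if $\theta_0$ contains $\tau_v$, that is, only if $\theta_0=\tau_v$. So if $\theta_0\ne\tau_v$, the mass tends to $0$.

Suppose that $\theta_0=\tau_v$. The ratio of $\gamma$-factors is then $1$. A constituent of multiplicity $b$ contributes to the Hilbert series the factor
\[
\frac{1+z^b}{(1-z^2)^{b(b+1)/2}},\qquad\frac1{(1-z^2)^{b(b-1)/2}}\qquad\text{or}\qquad\frac1{(1-z^2)^{b^2}},
\]
according as it gives a factor $\SO(b)$, $\mathrm{Sp}(b)$ or $\mathrm U(b)$ of $\mathsf K$. Each factor $\SO(b)$ thus produces an extra $2$. It is cancelled by $2^{l^\circ}$ if $b$ is odd, and by $|\mathfrak W|/|W(\mathsf K)|$ if $b$ is even. So the mass of \eqref{molien} tends to $1$. The generic orbit of $\mathsf K_{\mathbb C}$ in $\mathcal V$ is closed and free, so the covariants of an irreducible representation of $\mathsf K$ have rank equal to its dimension. Hence the integral of each character tends to its value at $1$, and \eqref{molien} tends to the Dirac measure at $1$.

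At an archimedean place, the same bounds hold on unit boxes with constants of polynomial growth. The rapid decrease of $\mathcal J$ then justifies the passage to the limit.
\end{proof}

\section{Completion of the proof}

Normalize the measure on $H(F_S)$ so that $K^S\subset H(\A^S)$ has volume $1$, and put
\[
C=2^{-l(\tau)-l(\xi)}\cL^S .
\]
For $\beta\in C_c^\infty(G(F_S))$ and cusp forms $\sv,\sv'$ on $H$ with parameter $\xi$, define
\[
\mathbb I(\beta;\sv,\sv')=\sum_{\su}\cP(\beta\su,\sv)\overline{\cP(\su,\sv')},\qquad
\mathbb J(\beta;\sv,\sv')=\sum_\pi\sum_{\su\in\pi}\alpha(\beta\su,\sv;\su,\sv').
\]
In the first sum $\su$ runs over an orthonormal basis of the space $\mathcal C$ of cusp forms on $G$ with parameter $\tau$. In the second, $\pi$ runs over the $L$-packet of $\tau_S$ on $G^\sharp$.

\begin{proposition}\label{relative}
We have
\begin{align*}
\mathbb I(\beta;\sv,\sv')&=C\bigl(\mathbb J(\beta;\sv,\sv')+\mathbb J(\epsilon\beta;\sv^\epsilon,\sv')\bigr)&&\text{in Case I},\\
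\sum_{\epsilon\in\mu_2(F_S)}\mathbb I(\beta^\epsilon;\sv,\sv')&=2C\,\mathbb J(\beta;\sv,\sv')&&\text{in Case II}.
\end{align*}
Here $\epsilon\beta$ is the left translate of $\beta$, and $\beta^\epsilon$ is its conjugate.
\end{proposition}

\begin{proof}
We may assume that $\sv'\in\sigma$. Take $\phi(g)=\int_{H(F_S)}\beta(g^{-1}h)\,h\sv'\,dh$, choose $f_t$ as in Section 7, and put
\[
\varphi_0=\lim_{t\to1/2}(t-\hf)^{l(\tau)}E(f_t,t)\in\cE_0 .
\]
Expand $D\varphi_0$ in an orthonormal basis of $\mathcal C$ and apply Proposition \ref{zeta}. Since $K^S\subset G(\A^S)$ has volume $1/\Delta^S$, we get
\[
\cP(D\varphi_0,\sv)=\lim_{t\to1/2}(t-\hf)^{l(\tau)}\frac{L^S(t+\hf,\tau\times\tau)}{\Delta^S\,b_\tau^S(t)}\cdot\mathbb I(\beta;\sv,\sv').
\]
The formula for the constant term gives
\[
\Phi(\varphi_0)=\lim_{t\to1/2}(t-\hf)^{l(\tau)}\frac{L^S(t,\tau\times\xi)L^S(2t,\tau,\R)}{b_\tau^S(t)}\cdot\phi_{1/2}.
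\]
The second limit divided by the first is $c_\xi C$. In Case II, translating $f_t$ by $\epsilon$ replaces $\beta$ by $\omega_\tau(\epsilon)\beta^\epsilon$. So Propositions \ref{star} and \ref{edge} give the asserted identities, with the right sides multiplied by $\pm c_\sigma$.

If the left side vanishes identically for $\sv'\in\sigma$, then so does the right side, as $c_\sigma\ne0$. Otherwise $\cP\ne0$ on $\pi\times\sigma$ for some $\pi\subset\mathcal C$, and $c_\sigma=1$ by Proposition \ref{gamma} (i) and Theorem \ref{lgp}. The sign is then $+$, because both sides are non-negative when $\sv=\sv'$ and $\beta$ is of positive type. In Case I this uses that $\alpha$ is semi-definite and invariant under the involution $(\su,\sv)\mapsto(\epsilon\su,\sv^\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $S$ so large that $\su$ and $\sv$ are fixed by the integral points of the full orthogonal groups outside $S$. Let $\widetilde\cP$ be the period over $[\Or(W)]$. Let $\widetilde\alpha$ be the integral of matrix coefficients over $\Or(W)(F_S)$, formed with the Petersson products of the full orthogonal groups. We must show that $|\widetilde\cP|^2=2C\widetilde\alpha$. An integral over $[\Or(W)]$ or $[\Or(V)]$ is half the average over $\mu_2(F_S)$ of the integrals of the translates over $[H]$ or $[G]$.

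$\bullet$ \underline{Case I}: Here $\Or(V)=G\times\mu_2$. After twisting $\Sigma$ by an automorphic character of $\mu_2(\A)$, we may regard $\Pi$ as a representation of $G(\A)$, and $\Or(W)$ as the subgroup $H\rtimes\langle\epsilon\rangle$ of $G$. By multiplicity one and the linear independence of matrix coefficients, Proposition \ref{relative} gives
\[
\cP(\mathsf x)\overline{\cP(\mathsf x')}=C\bigl(\alpha(\mathsf x;\mathsf x')+\alpha(\mathsf x^\epsilon;\mathsf x')\bigr).
\]
Here $\mathsf x$ and $\mathsf x'$ are pairs consisting of a vector in $\Pi$ and a cusp form on $H$ with parameter $\xi$. For $z\in\mu_2(F_S)$, let $\mathsf x_z$ be the restriction of $(z\su,z\sv)$ to $G\times H$. Then $\mathsf x_z^\epsilon=\mathsf x_{\epsilon z}$, and $\widetilde\cP(\su,\sv)$ is half the average of $\cP(\mathsf x_z)$. So $|\widetilde\cP(\su,\sv)|^2$ is $C/2$ times the average of $\alpha(\mathsf x_z;\mathsf x_{z'})$ over $z$ and $z'$. That average is $4\widetilde\alpha(\su,\sv;\su,\sv)$, with one factor $2$ from each Petersson product. This is the required formula.

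$\bullet$ \underline{Case II}: Let $\iota=-1_W$. Then $\Or(W)=H\times\langle\iota\rangle$ and $\Or(V)=G\rtimes\langle\iota\rangle$, and conjugation by $\iota$ on $G$ agrees with conjugation by $\epsilon=-1$. Write $\Sigma=\sigma\otimes\chi$. Both $\widetilde\cP$ and $\widetilde\alpha$ factor through the projection to the $\chi$-eigenspace of $\mu_2(F_S)$.

Restriction to $G(\A)$ identifies this eigenspace in $L^2([\Or(V)])$ with the functions on $[G]$ invariant under conjugation by $\iota$. Under this identification, the Petersson product and $\widetilde\cP$ are half of their counterparts on $G$. The period $\cP$ vanishes on the anti-invariant functions.

Let $\widetilde\beta\in C_c^\infty(\Or(V)(F_S))$ transform by $\chi$ on both sides. Its restriction $\beta$ to $G(F_S)$ satisfies $\beta^\epsilon=\beta$. Summing over an orthonormal basis of the cusp forms on $\Or(V)$ with parameter $\tau$, we get
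\[
\sum_\su\widetilde\cP(\widetilde\beta\su,\sv)\overline{\widetilde\cP(\su,\sv)}=\hf\,\mathbb I(\beta;\sv,\sv)=2^{-|S|}C\,\mathbb J(\beta;\sv,\sv).
\]
The local $L$-packets are stable under twisting by $\det$ \cite{CZ1}. So the sum of their characters is supported on $G(F_S)$, and
\[
\sum_\pi\sum_{\su\in\pi}\widetilde\alpha(\widetilde\beta\su,\sv;\su,\sv)=2^{-|S|-1}\,\mathbb J(\beta;\sv,\sv),
\]
where the extra $\hf$ comes from the Petersson product on $\Or(W)$. Thus the first sum is $2C$ times the second. By multiplicity one for $\Or(V)$ and linear independence, we may isolate $\Pi$. This gives $|\widetilde\cP|^2=2C\widetilde\alpha$.
\end{proof}

\appendix
\section{Two lemmas on Jacquet integrals}

We work over a local field. Let $(U,Y)$ be either $(U,Y)$ or $(U_0,Y_0)$ of Section 4. Write $Y=X^*\oplus Y'$, where $Y'\subset Fe+U'$ and $Y'\not\perp e$. Let $\mathscr E$ be a smooth representation of the Levi subgroup $M$ of $P_Y$. Put $N=\cN_X$ and $N_+=N\cap M$. Let $N_-$ be the intersection of $N$ with the radical opposite to $N_Y$, so that $N=N_+N_-$. Let $\mathscr K$ be the Hausdorff space of $(N_+,\psi_\nu)$-coinvariants of $\mathscr E$. The archimedean argument below adapts the shift equation of \cite[Chapter 15]{Wal}.

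\begin{lemma}\label{jacquet}
For a holomorphic section $f\in\Ind_{P_Y}(\mathscr E[t])$, the $\mathscr K$-valued integral
\[
\mathbf J_t(f)=\int_{N_-}f(n)\psi_\nu^{-1}(n)\,dn
\]
converges for $\Re t\gg0$. It extends to an entire function, which depends continuously on $f$.
\end{lemma}

\begin{proof}
Convergence follows from moderate growth. Suppose first that the field is $p$-adic. A subspace $Q$ in the closure of the $N$-orbit of $Y$ satisfies $\dim Q\cap(X+Y')\ge\dim Y'$. If $\psi_\nu$ is trivial on $N\cap N_Q$, then Lemma \ref{orbits} shows that $Q$ lies in the orbit itself. The boundary of the orbit is compact. So averaging $f$ against $\psi_\nu^{-1}$ over a large compact subgroup of $N$, independent of $t$, makes it vanish on the boundary. The integral then has compact support.

Now let the field be archimedean, and use complexified Lie algebras. Choose a complement $\mathfrak s\subset\mathfrak{so}(U')$ to $\mathfrak p_Y+\mathfrak n$ in $\mathfrak g=\mathfrak{so}(U)$. Let $\mathscr D$ be the space of formal expressions
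\[
f\longmapsto\sum_k\int_{N_-}A_k(n)\,(\partial_kf)(n)\,\psi_\nu^{-1}(n)\,dn .
\]
Here the $\partial_k$ are ordered monomials in a basis of $\mathfrak s$, and $A_k$ is a polynomial in $n$ and $t$ with values in $(\mathfrak n_+-d\psi_\nu)\mathcal U(\mathfrak m)\backslash\mathcal U(\mathfrak m)$. The decomposition $\mathfrak g=\Ad(n)^{-1}\mathfrak p_Y\oplus\mathfrak n_-\oplus\mathfrak s$ depends polynomially on $n$. So integration by parts makes $\mathscr D$ a right $\mathcal U(\mathfrak g)$-module.

Filter $\mathscr D$ by the degree of $\partial_k$. On the graded pieces, $\mathfrak n-d\psi_\nu$ acts by differentiating polynomials and by right multiplication on their values. So it acts locally nilpotently. If an element is $(\mathfrak n,d\psi_\nu)$-equivariant, then its top coefficients $A_k$ are constant in $n$ and induce endomorphisms of $\mathscr K$. The expressions $A_k\circ\mathbf J\circ\partial_k$ are themselves equivariant, so we may subtract them and use induction. Hence they span the equivariant elements.

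Now $\mathfrak n$ is the part of weight at least $2$ for an even nilpotent element, and $d\psi_\nu$ is the associated character. By Skryabin's theorem \cite{Skr}, a $\mathfrak g$-module on which $\mathfrak n-d\psi_\nu$ is locally nilpotent is generated by its equivariant vectors. Let $p(g)>0$ be the squared norm of the Pl\"ucker vector of $g^{-1}Y$. It is a polynomial on $N_-$, and $f/p$ is a section for $t+t_0$, with a fixed $t_0>0$. Applying the above to the expression with the single coefficient $p(n)$, we obtain
\[
\mathbf J_t(f)=\sum_kA_k(t)\,\mathbf J_{t+t_0}\bigl(u_k(f/p)\bigr)\qquad(\Re t\gg0),
\]
with $u_k\in\mathcal U(\mathfrak g)$ and continuous endomorphisms $A_k(t)$ of $\mathscr K$ which are polynomial in $t$. Iterating this identity gives the continuation.
\end{proof}

\begin{lemma}\label{leading}
Let $I$ be a standard module induced from a maximal parabolic subgroup. Let $\mathcal M f=\int_Nf(wn)\,dn$ be its intertwining integral, where $N$ is the radical of the associated standard parabolic subgroup. Let $\chi$ be a unitary character of $N$, and let $\mathsf b$ be a continuous $(N,\chi)$-equivariant functional on $I$. Suppose that
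\[
\mathsf b(f)=\int_N\lambda(f(wn))\chi^{-1}(n)\,dn
\]
for all $f$ with compact support in the big cell, where $\lambda$ is a continuous functional on the inducing representation. Let $a$ run over the split centre of the Levi subgroup, and define $\omega$ by $\mathcal M(af)=\omega(a)\mathcal Mf$. Then, as $a$ contracts $N$,
\[
\omega(a)^{-1}\mathsf b(af)\longrightarrow\lambda(\mathcal Mf)\qquad\text{for all }f\in I .
\]
\end{lemma}

\begin{proof}
The function $\mathsf b(af)$ has an asymptotic expansion whose leading coefficients are functionals on the Jacquet module of $I$ along $N$. In the $p$-adic case this holds because $\chi(ana^{-1})$ becomes trivial on any compact set. For the archimedean case see \cite[\S15.2]{Wal}. By Langlands' lemma \cite[IV.4, XI.2]{BW}, the exponent $\omega$ strictly dominates all others, and $\mathcal M$ maps its generalized eigenspace isomorphically onto the inducing representation. So the limit exists and has the form $\lambda'(\mathcal Mf)$. For $f$ with compact support in the big cell,
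\[
\omega(a)^{-1}\mathsf b(af)=\int_N\lambda(f(wn))\chi^{-1}(ana^{-1})\,dn\longrightarrow\lambda(\mathcal Mf).
\]
Hence $\lambda'=\lambda$.
\end{proof}

\end{document}
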